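\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsfonts}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Sym}{\mathrm{Sym}}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\theoremstyle{plain}
\newtheorem{teor}{Theorem}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lem}[teor]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[teor]{Definition}
\newtheorem*{oss}{Remark}

\title[Fully non-linear equations in Lagrangian and calibrated geometry]{Fully non-linear elliptic equations on compact manifolds in Lagrangian and calibrated geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the Calabi problem for the Lagrangian Monge-Amp\`ere operator of Harvey and Lawson. On every compact almost Hermitian manifold, and hence on every compact symplectic manifold with a compatible metric, this operator can be prescribed up to a constant factor by a smooth admissible potential. We deduce this from a priori estimates for a class of concave equations on manifolds with a $G$-structure, following the scheme of Sz\'ekelyhidi and of Gentili and Zhang. No assumption is made on curvature or torsion. Both the second order estimate and the Liouville-type theorem rest on one inequality in the Lie algebra of $G$. This inequality also holds in special Lagrangian, associative, coassociative and Cayley geometry, and we obtain a Calabi-Yau--type theorem in each of them.
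\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g,J)$ be an almost Hermitian manifold of real dimension $2n$. A tangent $n$-plane is called \emph{Lagrangian} if $J$ maps it onto its orthogonal complement. For a symmetric endomorphism $A$ of $T_xM$, the endomorphism $\frac12(A+JAJ)$ anticommutes with $J$, so its eigenvalues have the form $\pm\mu_1,\dots,\pm\mu_n$ with $\mu_j\geq0$. Set
\[
\Lambda_\epsilon(A):=\frac12\tr A+\sum_{j=1}^n\epsilon_j\mu_j\,,\qquad \epsilon\in\{\pm1\}^n\,.
\]
The smallest of these $2^n$ numbers is the minimum of the trace of $A$ over all Lagrangian planes, and we call $A$ \emph{Lagrangian positive} if it is positive. The product
\[
\mathsf M(A):=\prod_{\epsilon\in\{\pm1\}^n}\Lambda_\epsilon(A)
\]
is a polynomial in $A$. It is the \emph{Lagrangian Monge-Amp\`ere operator}, discovered by Harvey and Lawson \cite{HLlag} as the counterpart in symplectic geometry of the real, complex and quaternionic Monge-Amp\`ere operators. When $M$ is compact, the corresponding Calabi problem is to solve
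\begin{equation}\label{LMA}
\mathsf M(g+\nabla^2\phi)=b\,\mathrm e^H\,,\qquad g+\nabla^2\phi\ \text{ Lagrangian positive}\,,
\end{equation}
for $(\phi,b)\in C^\infty(M,\R)\times\R_+$. Here $\nabla$ is the Levi-Civita connection and $H$ is an arbitrary smooth function.

For the other three operators this problem has a long history. The complex case was solved by Yau \cite{Yau} on K\"ahler manifolds, by Tosatti and Weinkove \cite{TW} on Hermitian manifolds and by Chu, Tosatti and Weinkove \cite{CTW} on almost Hermitian manifolds. The real case is due to Li \cite{Li} and Urbas \cite{Urbas}. The quaternionic case, proposed by Alesker and Verbitsky \cite{AV}, has been solved in the presence of a metric which is flat hyperk\"ahler \cite{Alesker}, hyperk\"ahler \cite{DS} or locally conformally hyperk\"ahler \cite{GV2}. Sz\'ekelyhidi \cite{Sze} treated general concave functions of the eigenvalues of the real or complex Hessian. His estimates were carried over to almost Hermitian manifolds in \cite{CHZ}, and to the quaternionic Hessian by Gentili and Zhang \cite{GZ} and by Gentili and Vezzoni \cite{GV}. For recent progress on the quaternionic and octonionic Dirichlet problems see \cite{MZZ,MWZ}.

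Much less is known about $\mathsf M$. Harvey and Lawson \cite{HLlag,HLinh} obtained continuous viscosity solutions of the Dirichlet problem, and on Euclidean domains one has Krylov's theory of Bellman equations with constant coefficients \cite{Krylov}. As far as we know, the solvability of \eqref{LMA} has remained open even on K\"ahler manifolds. For $n\geq2$ the operator $\mathsf M$ is not a function of the eigenvalues of the real, complex or quaternionic Hessian, so the results of the previous paragraph do not apply. The same difficulty arises in the potential theories attached to calibrations \cite{HLcal,HLpot}. In the present paper we treat these geometries together.

\medskip
We first describe the geometric setting. Let $m\geq2$ and let $G\subseteq\mathrm O(m)$ be a closed subgroup which acts transitively on the unit sphere, with Lie algebra $\g$. We identify a subspace of $\R^m$ with the orthogonal projection $P$ onto it and write $P^\perp=I-P$. Matrices carry the norm $|B|^2=\tr(BB^T)$. Let $\G$ be a non-empty compact $G$-invariant family of non-zero subspaces.

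\begin{defn}\label{def_tilt}
The family $\G$ is \emph{tiltable} if for one, and hence for every, unit vector $V$ there is a linear map $V^\perp\to\g$, $z\mapsto\xi_z$, such that $\xi_zV=z$ and
\begin{equation}\label{tilt}
|P^\perp\xi_zP|^2\leq 2\,|Pz|^2\qquad\text{for all }P\in\G\text{ with }PV=0\,.
\end{equation}
\end{defn}

The left-hand side of \eqref{tilt} is the squared speed at which the rotation $\xi_z$ moves $P$, and $|Pz|^2$ is the part of it which is directed towards $V$. In Lemma \ref{lem_examples} we check that the following families are tiltable:
\begin{enumerate}
\item[(a)] the real planes of a given dimension, with $G=\mathrm O(m)$;
\item[(b)] the complex planes of a given dimension, with $G=\mathrm U(n)$;
\item[(c)] the Lagrangian planes, with $G=\mathrm U(n)$;
\item[(d)] the special Lagrangian planes, with $G=\mathrm{SU}(n)$, $n\geq2$;
\item[(e)] the associative planes, or the coassociative planes, with $G=\mathrm G_2$;
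\item[(f)] the Cayley planes, with $G=\mathrm{Spin}(7)$.
\end{enumerate}

Let $(M,g)$ be a compact connected Riemannian $m$-manifold without boundary, endowed with a \emph{$G$-structure}, that is a reduction of its orthonormal frame bundle to $G$. The structure need not be preserved by $\nabla$. Fix a smooth symmetric $2$-tensor $\chi$ and a smooth linear bundle map $W\colon T^*M\to\Sym^2T^*M$. We study the equation
\begin{equation}\label{eq_main}
F(A)=h\,,\qquad A:=\chi+\nabla^2\phi+W(d\phi)\,,
\end{equation}
where $h\in C^\infty(M,\R)$ and $A$ is read in any $G$-frame. The function $F$ is smooth and $G$-invariant. It is defined on a $G$-invariant open convex cone $\Gamma\subsetneq\Sym(m,\R)$ which contains
\[
\Gamma_\G:=\{B\in\Sym(m,\R)\mid \tr(PB)>0\text{ for all }P\in\G\}\,.
\]
The function $\phi$ is \emph{admissible} if $A\in\Gamma$ everywhere. Our hypotheses on $F$ are those of \cite{Sze,GZ}:
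\begin{enumerate}
\item[C1)] $F$ is concave and its gradient $F'(B)\in\Sym(m,\R)$ is positive definite for every $B\in\Gamma$.
\item[C2)] $\sup_{\partial\Gamma}F<\inf_Mh$, where $\sup_{\partial\Gamma}F=\sup_{B_0\in\partial\Gamma}\limsup_{B\to B_0}F(B)$.
\item[C3)] $\lim_{t\to\infty}F(tB)=\sup_\Gamma F$ for every $B\in\Gamma$.
\end{enumerate}
A smooth function $\underline\phi$, with associated tensor $\underline A$, is a \emph{$\mathcal C$-subsolution} if for every $x\in M$ and every unit vector $e\in T_xM$ there is $t>0$ such that
\[
\underline A+t\,e\otimes e\in\Gamma\qquad\text{and}\qquad F(\underline A+t\,e\otimes e)>h(x)\,.
\]

We can now state the a priori estimate.

\begin{teor}\label{teor_main}
Suppose that $\G$ is tiltable, that C1--C3 hold and that \eqref{eq_main} has a $\mathcal C$-subsolution $\underline\phi$. Then every smooth admissible solution $\phi$ with $\sup_M\phi=0$ satisfies
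\[
\|\phi\|_{C^{2,\alpha}}\leq C\,,
\]
where $\alpha\in(0,1)$ and $C$ depend only on the $G$-structure and on $\G$, $F$, $\chi$, $W$, $h$ and $\underline\phi$.
\end{teor}

The real and complex equations of \cite{Sze,CHZ} correspond to the families of real lines and of complex lines.

\medskip
Our first application is the solution of \eqref{LMA}, together with the associated Hessian equations. For $1\leq k\leq2^n$ let $\mathsf M_k(A)$ be the $k$-th elementary symmetric function of the numbers $\Lambda_\epsilon(A)$. We call $A$ \emph{Lagrangian $k$-positive} if $\mathsf M_1(A),\dots,\mathsf M_k(A)$ are positive. For $k=2^n$ we recover $\mathsf M$ and Lagrangian positivity.

\begin{teor}\label{teor_Lag}
Let $(M,g,J)$ be a compact connected almost Hermitian manifold of real dimension $2n$. Let $1\leq k\leq 2^n$ and let $\chi$ be a smooth Lagrangian $k$-positive tensor, for instance $\chi=g$. For every $H\in C^\infty(M,\R)$ there is a unique pair $(\phi,b)\in C^\infty(M,\R)\times\R_+$ such that $\chi+\nabla^2\phi$ is Lagrangian $k$-positive and
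\[
\mathsf M_k(\chi+\nabla^2\phi)=b\,\mathrm e^H\,,\qquad\sup_M\phi=0\,.
\]
In particular \eqref{LMA} is always solvable.
\end{teor}

The second application concerns calibrated geometry. Each of the families (a)--(f) is a single $G$-orbit, so it carries an invariant probability measure $dP$. For $A\in\Gamma_\G$ and $p>0$ set
\[
\mathsf D_p(A):=\left(\int_\G\tr(PA)^{-p}\,dP\right)^{-1}.
\]
Up to a constant factor, $\mathsf D_p$ is the real Monge-Amp\`ere operator for real lines and $p=m/2$, and the complex one for complex lines and $p=n$. It is therefore a substitute for the determinant in the other geometries.

\begin{teor}\label{teor_cal}
Let $\G$ be the family of special Lagrangian, associative, coassociative or Cayley planes, and let $M$ be a compact connected manifold with the corresponding $\mathrm{SU}(n)$-, $\mathrm G_2$- or $\mathrm{Spin}(7)$-structure. Let $p\geq\frac12\dim\G$ and let $\chi$ be a smooth tensor with values in $\Gamma_\G$. For every $H\in C^\infty(M,\R)$ there is a unique pair $(\phi,b)\in C^\infty(M,\R)\times\R_+$ such that
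\[
\mathsf D_p(\chi+\nabla^2\phi)=b\,\mathrm e^H\,,\qquad\chi+\nabla^2\phi\in\Gamma_\G\,,\qquad\sup_M\phi=0\,.
\]
\end{teor}

Our starting point is the paper of Gentili and Zhang \cite{GZ}, which shows that the method of \cite{DK,Sze} survives a change of structure group. One bounds the second derivatives by the square of the gradient, and a Liouville-type theorem then bounds the gradient. Two steps of this scheme depend on the geometry. The first is the control of the third order terms, which in \cite{GZ} comes from the flatness of the metric and a square root in the test function. The second is the behaviour of the cone $\Gamma$ on functions which are constant in some directions. We show that \eqref{tilt} takes care of both.

\medskip
The plan of the paper is the following. In section \ref{C0} we obtain the $C^0$-estimate by the Alexandroff-Bakelman-Pucci method. Section \ref{Hessian} contains the bound for the full Hessian in terms of the gradient. In section \ref{Blow-up} we reduce the gradient estimate to a Liouville-type theorem, which we prove in section \ref{Liouville}. The proof of Theorem \ref{teor_main} is completed in section \ref{C2a}. In the last section we verify that the families above are tiltable and prove Theorems \ref{teor_Lag} and \ref{teor_cal}.

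\section{$C^0$-estimate}\label{C0}

Until the end of section \ref{C2a} we work under the hypotheses of Theorem \ref{teor_main}. After replacing $\chi$ by $\underline A$ and $\phi$ by $\phi-\underline\phi$ plus a constant, we may assume that $\underline\phi=0$ and $\sup_M\phi=0$.

The open convex cone $\Gamma$ contains the positive definite matrices. Hence adding a positive semidefinite matrix preserves $\Gamma$, and by C1 it does not decrease $F$. By compactness of the unit tangent bundle there are then $\delta,R>0$ such that
\begin{equation}\label{sub}
\chi-2\delta I+R\,e\otimes e\in\Gamma\,,\qquad F(\chi-2\delta I+R\,e\otimes e)>h(x)
\end{equation}
for all $x\in M$ and all unit vectors $e\in T_xM$. In particular $h(M)$ lies in a compact interval $\I\subset(\sup_{\partial\Gamma}F,\sup_\Gamma F)$. We write $C$ and $O(\cdot)$ for bounds depending only on the data. They depend on $h$ only through $\|h\|_{C^2}$, $\I$, $\delta$ and $R$.

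For a solution $\phi$ we set
\[
\Phi:=F'(A)\,,\qquad\F:=\tr\Phi\,,\qquad Lu:=\tr\big(\Phi(\nabla^2u+W(du))\big)\,.
\]
Thus $-L\phi=\tr(\Phi(\chi-A))$. We also need the $G$-invariant cone
\[
\Gamma^*:=\{a\in\Sym(m,\R)\mid\tr(aB)\geq0\text{ for all }B\in\Gamma\}\,.
\]

\begin{lem}\label{lem_basic}
The following properties hold.
\begin{enumerate}
\item[(i)] Every non-zero $a\in\Gamma^*$ is a finite sum $\sum_jc_jP_j$ with $c_j>0$ and $P_j\in\G$. Moreover $\tr B>0$ for all $B\in\Gamma$.
\item[(ii)] $\Phi\in\Gamma^*$ and $\F\geq C^{-1}$.
\item[(iii)] At every point either $-L\phi\geq\delta\F$ or $\Phi\geq\delta R^{-1}\F\,I$.
\end{enumerate}
\end{lem}
\begin{proof}
The convex cone generated by $\G$ is closed, because $\G$ is compact and its elements have trace at least $1$. Its dual cone has the non-empty interior $\Gamma_\G\subseteq\Gamma$, so by the bipolar theorem it contains $\Gamma^*$. Since $\Gamma$ is not the whole space, $\Gamma^*$ has a non-zero element. The average of this element over $G$ is a positive multiple of $I$, by transitivity on the sphere. As $\Gamma$ is open, (i) follows.

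By concavity we have
\begin{equation}\label{conc}
F(B)\leq F(A)+\tr(\Phi(B-A))\qquad\text{for all }B\in\Gamma\,.
\end{equation}
Replace $B$ by $tB$ and let $t\to\infty$. Then C3 gives $\tr(\Phi B)\geq0$. Next fix $t_0$ with $F(t_0I)>\max\I$. From \eqref{conc} and $\tr(\Phi A)\geq0$ we get $t_0\F\geq F(t_0I)-\max\I$, which proves (ii).

Finally \eqref{sub} and \eqref{conc} give $-L\phi\geq2\delta\F-R\langle\Phi e,e\rangle$ for every unit vector $e$, and this implies (iii).
\end{proof}

The argument for the next bound is due to B\l ocki \cite{Blocki}. We use it in the form given in \cite{Sze,GZ}.

\begin{prop}\label{prop_C0}
We have $\|\phi\|_{C^0}\leq C$.
\end{prop}
\begin{proof}
Since $\tr A>0$, the non-negative function $-\phi$ satisfies the uniformly elliptic inequality $\Delta(-\phi)+\tr W(d(-\phi))\leq C$. Its infimum is zero. The weak Harnack inequality \cite[Theorem 8.18]{GT}, applied along a finite chain of coordinate balls, gives $\|\phi\|_{L^1}\leq C$.

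Take a coordinate ball $B_1$ of uniform size centered at a minimum point of $\phi$. Let $v=\phi+\epsilon|x|^2$ and
\[
\Sigma:=\{x\in B_1\mid |Dv(x)|\leq\epsilon/2,\ v(y)\geq v(x)+Dv(x)\cdot(y-x)\text{ for all }y\in B_1\}\,.
\]
We have $v\geq v(0)+\epsilon$ on $\partial B_1$. Hence $Dv(\Sigma)$ contains the ball of radius $\epsilon/2$, and $\epsilon^m\leq C\int_\Sigma\det D^2v$.

On $\Sigma$ we have $|d\phi|\leq C\epsilon$ and $D^2\phi\geq-2\epsilon I$. So we can fix $\epsilon\in(0,1)$, depending only on the data, such that $A-\chi+2\delta I\geq0$ on $\Sigma$. If this tensor had a unit eigenvector $e$ with eigenvalue at least $R$, we would have $A\geq\chi-2\delta I+R\,e\otimes e$, and \eqref{sub} would give $F(A)>h$. Therefore $0\leq D^2v\leq CI$ on $\Sigma$, and $\mathrm{Vol}(\Sigma)\geq C^{-1}$. Taking $y=0$ in the definition of $\Sigma$ shows that $\phi\leq\inf_M\phi+1$ there. The $L^1$-bound now controls $\inf_M\phi$.
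\end{proof}

\section{Hessian estimate}\label{Hessian}

The goal of this section is the following bound.

\begin{prop}\label{prop_C2}
We have $\|\nabla^2\phi\|_{C^0}\leq CK$, where $K:=\|\nabla\phi\|_{C^0}^2+1$.
\end{prop}

The test function has the form introduced by Chou and Wang \cite{CW} and by Hou, Ma and Wu \cite{HMW}. As in \cite{CTW,CM,CHZ}, we apply it to the largest eigenvalue of the real Hessian. In those papers the good third order terms come from explicit formulas for the second derivatives of $F$. We obtain them instead by rotating the frame inside $G$ while differentiating the equation. This is in the spirit of Krylov's method of quasiderivatives \cite{Krylov}.

We begin by extending \eqref{tilt} to planes which are not orthogonal to $V$.

\begin{lem}\label{lem_tilt}
For every unit vector $V$ and every $z\perp V$ there is $\xi\in\g$ such that $\xi V=z$, $|\xi|\leq C|z|$ and
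\[
|P^\perp\xi P|\leq\sqrt2\,|Pz|+C|z||PV|\qquad\text{for all }P\in\G\,.
\]
\end{lem}
\begin{proof}
By $G$-invariance it is enough to consider one vector $V$, and we take $\xi=\xi_z$. The inequality is clear if $|PV|\geq\frac12$. Otherwise the unit vector $V'=P^\perp V/|P^\perp V|$ satisfies $|V-V'|\leq2|PV|$. The orbit map from $G$ onto the sphere is a submersion, so there is $\gamma\in G$ with $\gamma V=V'$ and $|\gamma-I|\leq C|PV|$. Then $P'=\gamma^{-1}P\gamma$ belongs to $\G$, and it satisfies $P'V=0$ and $|P-P'|\leq C|PV|$. We conclude by applying \eqref{tilt} to $P'$.
\end{proof}

Fix a point $x_0\in M$ and a $G$-frame at $x_0$. By Lemma \ref{lem_basic} we can write there
\[
\Phi=\sum_jc_jP_j\,,\qquad c_j>0\,,\quad P_j\in\G\,,\quad\sum_jc_j\leq\F\,.
\]
We use the notation
\[
\langle v,w\rangle_\Phi:=\langle\Phi v,w\rangle\,,\qquad|v|_\Phi^2=\sum_jc_j|P_jv|^2\,,\qquad E:=\tr(\Phi A^2)=\sum_jc_j|AP_j|^2\,.
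\]

\begin{lem}\label{lem_diff}
Let $V\in T_{x_0}M$ be a unit vector. Then
\begin{equation}\label{first}
|\tr(\Phi\nabla_VA)|\leq C\big(\F+\sqrt{\F E}\big)\,.
\end{equation}
Moreover there is a skew-symmetric matrix $\nu$, with $|\nu|\leq C$, having the following property. For any $\xi\in\g$ put
\[
\zeta_j:=P_j^\perp\xi P_j\,,\qquad Z_j:=\zeta_j+\nu P_j\,,\qquad\Z:=\Big(\sum_jc_j|\zeta_j|^2\Big)^{1/2}.
\]
Then
\begin{equation}\label{second}
\begin{split}
\tr(\Phi\nabla^2_{V,V}A)+4\sum_jc_j\tr(Z_j\nabla_VA)&+2\sum_jc_j\tr(AZ_jZ_j^T)\\
&\geq-C|\xi|\sqrt E\,\Z-C(1+|A|)\big(\F+\sqrt\F\,\Z\big)\,.
\end{split}
\end{equation}
\end{lem}
\begin{proof}
Let $x(t)$ be the geodesic with initial velocity $V$, and let $A(t)$ be the matrix of $A$ in the parallel transport of the chosen frame. Using a fixed finite set of local sections of the $G$-structure, extend the same frame to a $G$-frame along $x(t)$. It differs from the parallel frame by a matrix $Q(t)\in\mathrm O(m)$ with $Q(0)=I$ and $|Q'(0)|+|Q''(0)|\leq C$. Set $\nu=Q'(0)$.

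The invariance of $F$ and \eqref{conc} give
\[
h(x(t))=F\big(\mathrm e^{-t\xi}Q(t)^TA(t)Q(t)\mathrm e^{t\xi}\big)\leq h(x_0)+\tr(\Phi(t)A(t))-\tr(\Phi A(0))\,,
\]
where $\Phi(t):=Q(t)\mathrm e^{t\xi}\Phi\,\mathrm e^{-t\xi}Q(t)^T$ and $\Phi$ is the fixed matrix at $x_0$. Equality holds at $t=0$. Therefore
\begin{gather}
\tr(\Phi\nabla_VA)+\tr(\Phi'(0)A)=dh(V)\,,\label{d1}\\
\tr(\Phi\nabla^2_{V,V}A)+2\tr(\Phi'(0)\nabla_VA)+\tr(\Phi''(0)A)\geq\nabla^2h(V,V)\geq-C\F\,.\label{d2}
\end{gather}
For $\xi=0$ we have $\Phi'(0)=[\nu,\Phi]$. Since $|\Phi A|^2\leq\F E$, \eqref{first} follows from \eqref{d1}.

For general $\xi$ we have $[\xi,P_j]=\zeta_j+\zeta_j^T$, and so
\[
\Phi'(0)=[\nu+\xi,\Phi]=\sum_jc_j(Z_j+Z_j^T)\,.
\]
Thus the middle terms of \eqref{second} and \eqref{d2} agree. We also get $|[\xi,\Phi]|\leq2\sqrt\F\,\Z$, whence
\[
\Phi''(0)=[\xi,[\xi,\Phi]]+2[\nu,[\xi,\Phi]]+O(\F)=\sum_jc_j[\xi,\zeta_j+\zeta_j^T]+O\big(\F+\sqrt\F\,\Z\big)\,.
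\]
Setting $D_j:=[\xi,\zeta_j+\zeta_j^T]-2\zeta_j\zeta_j^T$, we obtain
\[
\Phi''(0)-2\sum_jc_jZ_jZ_j^T=\sum_jc_jD_j+O\big(\F+\sqrt\F\,\Z\big)\,.
\]
The matrix $D_j$ is symmetric and $|D_j|\leq C|\xi||\zeta_j|$. From $P_j\xi P_j^\perp=-\zeta_j^T$ we see that $P_j^\perp D_jP_j^\perp=0$. It follows that $|\tr(AD_j)|\leq C|AP_j||\xi||\zeta_j|$. By the Cauchy-Schwarz inequality $\sum_jc_j|\tr(AD_j)|\leq C|\xi|\sqrt E\,\Z$, and \eqref{second} follows from \eqref{d2}.
\end{proof}

\begin{proof}[Proof of Proposition $\ref{prop_C2}$]
Let $\lambda_1$ be the largest eigenvalue of $A$. Since $\tr A>0$, we have $\lambda_1>0$ and $|A|\leq C\lambda_1$. Consider the continuous function $\log\lambda_1+\psi$, where
\[
\psi:=\frac{|\nabla\phi|^2}{24K}+\beta(\phi)\,,\qquad\beta(t):=\mathrm e^{-St}\,,
\]
and $S\geq1$ will be chosen below. Until then our constants do not depend on $S$. As $\phi\leq0$, we have
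\begin{equation}\label{beta}
-\beta'=|\beta'|\geq S\,,\qquad\beta''=S|\beta'|\,.
\end{equation}
Let $x_0$ be a maximum point of $\log\lambda_1+\psi$. Put $\lambda=\lambda_1(x_0)$ and let $V$ be a corresponding unit eigenvector. For fixed $S$ the function $\psi$ is bounded, by Proposition \ref{prop_C0}. So it is enough to prove that $\lambda\leq CK$, and we may assume $\lambda\geq K$. Then $|\nabla^2\phi|\leq C\lambda$ at $x_0$, where all the computations below take place.

We extend $L$ to tensors by $L=\Phi^{ik}\nabla^2_{i,k}+\nabla_Y$. Here the vector $Y$ is defined by $du(Y)=\tr(\Phi W(du))$, so that $|Y|\leq C\F$.

\smallskip
{\bf Step 1.} Commutation of derivatives. For a unit vector $X$ the Ricci identity gives $(L\,d\phi)(X)=\tr(\Phi\nabla_XA)+O(\F\sqrt K)$. By \eqref{first},
\begin{equation}\label{Ldphi}
|L\,d\phi|\leq C\big(\F\sqrt K+\sqrt{\F E}\big)\leq C\F\lambda\,.
\end{equation}
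Let $E_0:=\tr(\Phi(\nabla^2\phi)^2)$, so that $E\leq2E_0+CK\F$. The first inequality in \eqref{Ldphi} yields
\begin{equation}\label{Lgrad}
L|\nabla\phi|^2=2E_0+2\langle L\,d\phi,d\phi\rangle\geq E_0-CK\F\,.
\end{equation}
The Ricci identity and the Leibniz rule also give
\begin{align*}
\tr(\Phi\nabla^2_{V,V}A)&=(L\nabla^2\phi)(V,V)+O(\F\lambda)\,,\\
(LA)(V,V)&=(L\nabla^2\phi)(V,V)+W(L\,d\phi)(V,V)+O(\F\lambda)\,.
\end{align*}
In view of \eqref{Ldphi}, we conclude that
\begin{equation}\label{comm4}
(LA)(V,V)=\tr(\Phi\nabla^2_{V,V}A)+O(\F\lambda)\,.
\end{equation}
In the same way, for all vectors $X$ and $X'$,
\begin{equation}\label{comm3}
(\nabla_XA)(V,X')=(\nabla_VA)(X,X')+O(\lambda|X||X'|)\,.
\end{equation}

\smallskip
{\bf Step 2.} The maximum principle. The tensor $T:=A-\lambda\mathrm e^{\psi(x_0)-\psi}g$ is negative semidefinite on $M$, and $T(V,\cdot)=0$ at $x_0$. Evaluate $T$ on the parallel transport of $V+tX'$ along the geodesic with initial velocity $X$. The resulting function of $t$ has a maximum at $t=0$, so
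\[
(\nabla^2_{X,X}T)(V,V)+4(\nabla_XT)(V,X')+2T(X',X')\leq0\,,\qquad(\nabla_XT)(V,V)=0\,.
\]
We apply Lemma \ref{lem_tilt} to
\[
z:=-\frac{\beta'}2\big(\nabla\phi-\langle\nabla\phi,V\rangle V\big)\,,
\]
and use the resulting $\xi$ in Lemma \ref{lem_diff}. Let $X$ run through an orthonormal basis of $P_j$, take $X'=Z_jX$, and sum with the weights $c_j$. Note that $Z_j=Z_jP_j$. Using \eqref{comm4} and \eqref{comm3}, we find that the left-hand side of \eqref{second} is at most
\[
\lambda\Big(-L\psi+|\nabla\psi|_\Phi^2-4\sum_jc_j\langle Z_j\nabla\psi,V\rangle+2\sum_jc_j|Z_j|^2\Big)+C\lambda\big(\F+\sqrt\F\,\Z\big)\,.
\]
We combine this with \eqref{second}, divide by $\lambda$, and estimate the terms containing $\nu$ by the Cauchy-Schwarz inequality. The result is
\begin{equation}\label{main1}
\begin{split}
L\psi\leq{}&|\nabla\psi|_\Phi^2-4\sum_jc_j\langle\zeta_j\nabla\psi,V\rangle+2\Z^2\\
&+C\Big(\F+\sqrt\F\big(\Z+|\nabla\psi|_\Phi\big)+\frac{|z|\sqrt E}\lambda\,\Z\Big)\,.
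\end{split}
\end{equation}

\smallskip
{\bf Step 3.} Completing the square. Put
\[
s:=|\beta'||\nabla\phi|_\Phi\,,\qquad\rho:=|\beta'|\frac{\sqrt{KE}}\lambda\,,\qquad\kappa:=\frac{\nabla|\nabla\phi|^2}{24K}\,.
\]
From $A^2\geq\lambda^2\,V\otimes V$ we get $|V|_\Phi\leq\sqrt E/\lambda$. Since $|z|\leq|\beta'|\sqrt K$, this gives
\[
|z||V|_\Phi\leq\frac{|z|\sqrt E}\lambda\leq\rho\,,\qquad|z|_\Phi\leq s+\rho\,,\qquad|\nabla\psi|_\Phi\leq|\kappa|_\Phi+s\,.
\]
By Lemma \ref{lem_tilt} we have $\Z\leq\sqrt2\,|z|_\Phi+C\rho$. Moreover $\xi$ is skew-symmetric and $\xi V=z$, so
\[
\langle\zeta_j\nabla\psi,V\rangle=\langle\xi P_j\nabla\psi,V-P_jV\rangle=-\langle P_j\nabla\psi,z\rangle+O\big(|z||P_jV||P_j\nabla\psi|\big)\,.
\]
Hence the first line on the right-hand side of \eqref{main1} is at most
\[
|\nabla\psi+2z|_\Phi^2+C\rho\,\big(|\kappa|_\Phi+s+\rho\big)\,.
\]
By our choice of $z$ we have $\nabla\psi+2z=\kappa+\beta'\langle\nabla\phi,V\rangle V$, and therefore $|\nabla\psi+2z|_\Phi\leq|\kappa|_\Phi+\rho$. Thus \eqref{main1} implies
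\begin{equation}\label{main2}
L\psi\leq3|\kappa|_\Phi^2+Cs\big(\rho+\sqrt\F\big)+C(\rho^2+\F)\,.
\end{equation}

\smallskip
{\bf Step 4.} Conclusion. We have $3|\kappa|_\Phi^2\leq12KE_0/(24K)^2=E_0/(48K)$. By \eqref{beta} and \eqref{Lgrad},
\[
L\psi-3|\kappa|_\Phi^2\geq\frac E{96K}-C\F-|\beta'|L\phi+\frac S{|\beta'|}s^2\,.
\]
We insert this in \eqref{main2} and absorb the term linear in $s$ by Young's inequality. Since $|\beta'|\geq S$, we obtain
\[
\frac E{96K}-|\beta'|L\phi\leq\frac{C_0}S|\beta'|(\rho^2+\F)\,,
\]
with $C_0$ independent of $S$. Now fix $S$ so that $C_0/S\leq\delta/2$. Then $|\beta'|\leq C$ by Proposition \ref{prop_C0}, and so $\rho^2\leq CKE/\lambda^2$. It follows that either $\lambda\leq CK$, as desired, or
\begin{equation}\label{main3}
\frac E{192K}+|\beta'|\Big(-L\phi-\frac\delta2\F\Big)\leq0\,.
\end{equation}
Inequality \eqref{main3} rules out the first case of Lemma \ref{lem_basic}(iii). In the second case we have $E\geq\delta R^{-1}\F\lambda^2$, while $|L\phi|\leq C\F\lambda$. Then \eqref{main3} gives $\lambda^2/K\leq C\lambda$, and again $\lambda\leq CK$.
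\end{proof}

\begin{oss}
The constant $2$ in \eqref{tilt} is exactly what is needed to complete the square in Step 3. For quaternionic lines the left-hand side of \eqref{tilt} is at least $4|Pz|^2$, so Theorem \ref{teor_main} says nothing about the quaternionic Monge-Amp\`ere equation. This agrees with the observation in \cite{DS} that in the quaternionic case concavity compensates only half of the bad third order term.
\end{oss}

\section{Blow-up analysis}\label{Blow-up}

Following \cite{DK,Sze,GZ}, we show that a failure of the gradient bound produces a non-constant entire solution of a degenerate equation.

\begin{defn}\label{def_sol}
A Lipschitz function $u\colon\R^m\to\R$ is a \emph{$\Gamma$-solution} if
\begin{enumerate}
\item[(i)] $\tr(aD^2u)\geq0$ in the sense of distributions for every $a\in\Gamma^*$;
\item[(ii)] $D^2w(y)\notin\Gamma$ whenever $w$ is smooth and $u-w$ has a local minimum at $y$.
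\end{enumerate}
\end{defn}

Both conditions are preserved by locally uniform limits of uniformly Lipschitz functions. For (ii) one makes the minimum strict by subtracting a small quadratic function from $w$, and uses that $\Gamma$ is open. The same argument, applied to mollifications of $u$, shows that (i) implies
\begin{equation}\label{visc}
\tr(aD^2w(y))\geq0\qquad\text{if $a\in\Gamma^*$ and $u-w$ has a local maximum at $y$.}
\end{equation}

\begin{prop}\label{prop_blowup}
Let $\phi_l$ be admissible solutions of \eqref{eq_main} with $\sup_M\phi_l=0$. Assume that their right-hand sides $h_l$ are bounded in $C^2$, take values in $\I$ and satisfy \eqref{sub}. If $\|\nabla\phi_l\|_{C^0}\to\infty$, then there is a bounded non-constant $\Gamma$-solution.
\end{prop}
\begin{proof}
Let $|\nabla\phi_l|$ attain its maximum $1/r_l$ at $x_l$. Identify $T_{x_l}M$ with $\R^m$ by a $G$-frame and set $u_l(y)=\phi_l(\exp_{x_l}(r_ly))$. By Propositions \ref{prop_C0} and \ref{prop_C2}, on any fixed ball and for large $l$ we have
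\[
|u_l|+|Du_l|+|D^2u_l|\leq C\,,\qquad|Du_l(0)|=1\,,
\]
with $C$ independent of the ball. A subsequence converges in $C^1_{\rm loc}$ to a bounded Lipschitz function $u$ with $|Du(0)|=1$.

On a fixed ball there is a $G$-frame which differs from the normal coordinate frame by $O(r_l)$. In this frame the tensor $A_l$ associated with $\phi_l$ satisfies
\begin{equation}\label{scaled}
r_l^2A_l=D^2u_l+o(1)
\end{equation}
uniformly. Since $A_l\in\Gamma$, condition (i) of Definition \ref{def_sol} holds for $u$.

Suppose that $u-w$ has a local minimum at $y$ and that $D^2w(y)\in\Gamma$. Choose $\epsilon>0$ with $B:=D^2w(y)-3\epsilon I\in\Gamma$. The functions $u_l-w+\epsilon|\cdot-\,y|^2$ have local minima at points $y_l\to y$. By \eqref{scaled} we have $A_l\geq r_l^{-2}B$ at these points, for large $l$. Then $\max\I\geq F(r_l^{-2}B)$, which contradicts C3. Hence (ii) holds as well.
\end{proof}

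\section{Liouville-type theorem}\label{Liouville}

The idea of comparing $u$ with a mollification of $u^2$ is due to Dinew and Ko\l odziej \cite{DK}. In \cite{DK,Sze,GZ} it is combined with an induction on the dimension, which uses that the restriction of the cone to one variable less is a cone of the same kind. This is not available for a group such as $\mathrm G_2$. We use instead a kernel with full support, which removes all the directions in the range of an element of $\Gamma^*$ at once. The next lemma deals with the remaining directions.

\begin{lem}\label{lem_quot}
Let $v$ be a bounded Lipschitz function satisfying condition {\rm(i)} of Definition $\ref{def_sol}$. If $v$ is invariant under the translations in the range of some non-zero $a\in\Gamma^*$, then $v$ is constant.
\end{lem}
\begin{proof}
Let $U$ be the range of $a$ and let $\pi$ be the orthogonal projection onto $U^\perp$. We may assume $\pi\neq0$. Fix $y_0\in\R^m$ and $r_0,\epsilon>0$. Put $r=|\pi(y-y_0)|$, and on $\{r\geq r_0\}$ consider
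\[
w(y):=\epsilon\,\vartheta(r)\,,\qquad\vartheta(r):=\log\big(1+\log(r/r_0)\big)\,.
\]
We have $\vartheta'>0$, $\vartheta''+\vartheta'/r<0$ and $\vartheta(r)\to\infty$ as $r\to\infty$. The function $v-w$ is $U$-invariant, so it attains its maximum over $\{r\geq r_0\}$.

Suppose that this happens at a point $y$ with $r>r_0$, and let $V=\pi(y-y_0)/r$. Then
\[
D^2w(y)=\epsilon\vartheta''\,V\otimes V+\epsilon\frac{\vartheta'}r(\pi-V\otimes V)\,.
\]
Write $a=\sum_jc_jP_j$ as in Lemma \ref{lem_basic}. Each $P_j$ is contained in $U$, so $P_jV=0$. Choose a non-zero $z\in U$, let $\xi=\xi_z$ be as in Definition \ref{def_tilt}, and set $a':=\pi\xi a\xi^T\pi$. By \eqref{tilt},
\[
\langle a'V,V\rangle=\langle az,z\rangle>0\,,\qquad\tr a'\leq\sum_jc_j|P_j^\perp\xi P_j|^2\leq2\langle az,z\rangle\,.
\]
Consequently
\[
\tr(a'D^2w(y))\leq\epsilon\langle az,z\rangle\Big(\vartheta''+\frac{\vartheta'}r\Big)<0\,.
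\]
On the other hand $a_t:=\mathrm e^{t\xi}a\,\mathrm e^{-t\xi}$ belongs to $\Gamma^*$, and $\pi a_t\pi=t^2a'+O(t^3)$ because $\pi a=0$. Since $D^2w=\pi D^2w\,\pi$, we get $\tr(a_tD^2w(y))<0$ for small $t\neq0$. This contradicts \eqref{visc}.

Thus $v-w\leq\sup_{\{r=r_0\}}v$ on $\{r\geq r_0\}$. Letting first $\epsilon\to0$ and then $r_0\to0$, we obtain $v\leq v(y_0)$ everywhere. As $y_0$ is arbitrary, $v$ is constant.
\end{proof}

\begin{prop}[Liouville-type Theorem]\label{prop_Liouville}
Every bounded $\Gamma$-solution is constant.
\end{prop}
\begin{proof}
Suppose that $u$ is a bounded non-constant $\Gamma$-solution. We may normalize it so that $\inf u=0$ and $\sup u=1$. Choose $y_0,y_1$ with $u(y_1)^2>u(y_0)$. Let $k$ be a Gaussian probability density with mean $y_1-y_0$, and write
\[
[f](y):=\int_{\R^m}f(y+y')k(y')\,dy'\,.
\]
If the variance of $k$ is small enough, then $[u^2](y_0)>u(y_0)$. So $q:=\sup([u^2]-u)$ is positive.

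Translate $u$ along a maximizing sequence for $[u^2]-u$. A subsequence of the translates converges locally uniformly to a $\Gamma$-solution $v$ with $0\leq v\leq1$. By dominated convergence,
\[
[v^2]-v\leq q\quad\text{on }\R^m\,,\qquad[v^2](0)-v(0)=q\,.
\]
The function $v$ is not constant, because $c^2-c\leq0$ for $c\in[0,1]$.

The function $[v^2]$ is smooth and $v-[v^2]$ has a minimum at the origin. Hence $D^2[v^2](0)\notin\Gamma$. By the Hahn-Banach theorem there is a non-zero $a\in\Gamma^*$ with $\tr(aD^2[v^2](0))\leq0$. Since $v\geq0$ and $\tr(aD^2v)\geq0$, we have $\tr(aD^2(v^2))\geq2\langle aDv,Dv\rangle$ in the sense of distributions, as one sees by mollifying $v$. Therefore
\[
0\geq\tr(aD^2[v^2](0))\geq2\int_{\R^m}\langle aDv,Dv\rangle\,k\,dy\,.
\]
As $k>0$ everywhere and $a\geq0$, it follows that $aDv=0$ almost everywhere. So $v$ is invariant under the translations in the range of $a$. By Lemma \ref{lem_quot} it is constant, a contradiction.
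\end{proof}

\section{Proof of Theorem \ref{teor_main}}\label{C2a}

Proposition \ref{prop_C2} controls the whole real Hessian, so the classical Evans-Krylov theory is enough for the last step.

\begin{proof}[Proof of Theorem $\ref{teor_main}$]
Propositions \ref{prop_blowup} and \ref{prop_Liouville} give $\|\nabla\phi\|_{C^0}\leq C$. Together with Propositions \ref{prop_C0} and \ref{prop_C2}, this yields $\|\phi\|_{C^2}\leq C$. By C2 the tensor $A$ then takes values in a compact set of the form
\[
\mathcal K=\{B\in\Gamma\mid F(B)\geq\min\I,\ |B|\leq C\}\,.
\]
The function
\[
\hat F(B'):=\min_{B\in\mathcal K}\big(F(B)+\tr(F'(B)(B'-B))\big)
\]
is concave and uniformly elliptic on $\Sym(m,\R)$, and it agrees with $F$ on $\mathcal K$. In local coordinates \eqref{eq_main} reads
\[
\hat F\big(\Theta(x)^T(D^2\phi+B(x))\Theta(x)\big)=h(x)\,,
\]
where $\Theta$ is the matrix of a smooth $G$-frame and $B$ is uniformly bounded in $C^1$. The Evans-Krylov theorem and its version for H\"older coefficients \cite[Theorems 6.6 and 8.1]{CC} give the $C^{2,\alpha}$-estimate.
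\end{proof}

The proof shows that the estimate is uniform for right-hand sides which are bounded in $C^2$, take values in a fixed interval $\I$ and satisfy \eqref{sub} with fixed $\delta$ and $R$.

\section{Proof of Theorems \ref{teor_Lag} and \ref{teor_cal}}

We first check the algebraic hypothesis. For the standard facts on $\mathrm G_2$ and $\mathrm{Spin}(7)$ used in the proof we refer to \cite{HLcal,SW}.

\begin{lem}\label{lem_examples}
The families {\rm(a)--(f)} of the introduction are tiltable.
\end{lem}
\begin{proof}
Each of the groups acts transitively on the unit sphere. We identify $2$-forms with skew-symmetric matrices by $(v\wedge w)y=\langle w,y\rangle v-\langle v,y\rangle w$. We look for $\xi_z$ in the form $z\wedge V+\eta_z$, where $\eta_z$ is skew-symmetric, linear in $z$, and annihilates $V$. Then $\xi_zV=z$. If $PV=0$, we have $|P^\perp\xi_zP|^2=|Pz|^2+|P^\perp\eta_zP|^2$. So we must arrange that $\xi_z\in\g$ and
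\begin{equation}\label{eta}
|P^\perp\eta_zP|^2\leq|Pz|^2\qquad\text{for }P\in\G\text{ with }PV=0\,.
\end{equation}

(a) Take $\eta_z=0$.

(b), (c) Write $z=cJV+w$ with $w\perp V,JV$, and take $\eta_z=Jw\wedge JV$. Then $\xi_z$ commutes with $J$. If $P$ is complex, then $PJV=0$ and $|P^\perp\eta_zP|=|PJw|=|Pz|$. If $P$ is Lagrangian, then $PJV=JV$ and $P^\perp J=JP$. Hence $P^\perp\eta_zPy=\langle JV,y\rangle JPw$, and
\[
|P^\perp\eta_zP|^2=|Pw|^2\leq c^2+|Pw|^2=|Pz|^2\,.
\]

(d) Let $J'$ be equal to $J$ on $\{V,JV\}^\perp$ and to zero on $V$ and $JV$. With $\eta_z=Jw\wedge JV-\frac c{n-1}J'$ we have $\xi_z\in\mathfrak{su}(n)$. For Lagrangian $P$, the map $J'$ sends the $(n-1)$-dimensional space $P\cap(JV)^\perp$ isometrically into $P^\perp$. Thus $|P^\perp\eta_zP|^2=|Pw|^2+\frac{c^2}{n-1}\leq|Pz|^2$.

(e) Let $\Omega$ be the associative $3$-form on $\R^7$, and let $C_u=u\times\cdot\,$, which corresponds to $\pm\iota_u\Omega$. Let $\R^7=\mathcal A\oplus\mathcal B$ be an orthogonal splitting with $\mathcal A$ associative and $\mathcal B$ coassociative. Then
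\[
\mathcal A\times\mathcal A\subseteq\mathcal A\,,\qquad\mathcal A\times\mathcal B\subseteq\mathcal B\,,\qquad\mathcal B\times\mathcal B\subseteq\mathcal A\,.
\]
It follows that, if $P$ is either $\mathcal A$ or $\mathcal B$,
\begin{equation}\label{cross}
|P^\perp C_uP|^2=3|u_{\mathcal B}|^2\,,
\end{equation}
where $u_{\mathcal B}$ is the component of $u$ in $\mathcal B$.

The Lie algebra $\g_2$ is the orthogonal complement of $\{\iota_u\Omega\mid u\in\R^7\}$. The projection of $z\wedge V$ onto $\g_2$ is $z\wedge V-\frac13\iota_u\Omega$, with $u=z\times V$. For this $u$ we have $\iota_u\Omega=z\wedge V+\theta$, where $\theta$ is the restriction of $\iota_u\Omega$ to $V^\perp$. Hence $z\wedge V-\frac12\theta\in\g_2$, and we take $\eta_z=-\frac12\theta$. Let $P$ be associative or coassociative, with $PV=0$. In both cases $u_{\mathcal B}=(Pz)\times V$. So \eqref{cross} gives $|P^\perp\eta_zP|^2\leq\frac14|P^\perp C_uP|^2=\frac34|Pz|^2$.

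(f) The Cayley form is $V\wedge\Omega+*\Omega$, where $\Omega$ is an associative form on $V^\perp$. So the Cayley planes contained in $V^\perp$ are coassociative. The orthogonal complement of $\mathfrak{spin}(7)$ consists of the forms $w\wedge V\pm\iota_w\Omega$ with $w\perp V$, the sign being fixed by the conventions. Since $\langle\iota_z\Omega,\iota_w\Omega\rangle=3\langle z,w\rangle$ as $2$-forms, we can take $\eta_z=\mp\frac13\iota_z\Omega$. By \eqref{cross}, $|P^\perp\eta_zP|^2=\frac13|Pz|^2$.

This proves \eqref{eta} in all cases.
\end{proof}

Both theorems are special cases of the following existence result.

\begin{prop}\label{prop_exist}
Let $\G$ be tiltable and let $\Gamma$ be as in the introduction. Let $F\colon\Gamma\to\R$ be smooth, concave and $G$-invariant. Assume that $\sup_{\partial\Gamma}F=-\infty$ and that
\begin{equation}\label{unbounded}
\lim_{t\to\infty}F(tB)=\lim_{t\to\infty}F(B+t\,e\otimes e)=\infty
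\end{equation}
for all $B\in\Gamma$ and all unit vectors $e$. If $\chi$ takes values in $\Gamma$, then for every $H\in C^\infty(M,\R)$ there is a unique pair $(\phi,c)\in C^\infty(M,\R)\times\R$ such that $\phi$ is admissible, $\sup_M\phi=0$ and $F(A)=H+c$.
\end{prop}
\begin{proof}
Concavity and \eqref{unbounded} imply $\langle F'(B)e,e\rangle>0$, so C1--C3 hold for every right-hand side. Put $H_t=tH+(1-t)F(\chi)$ and consider, for $t\in[0,1]$, the equation
\begin{equation}\tag{$*_t$}
F\big(\chi+\nabla^2\phi_t+W(d\phi_t)\big)=H_t+c_t\,.
\end{equation}
The pair $(0,0)$ solves $(*_0)$.

The set of $t$ for which $(*_t)$ has a smooth admissible solution is open. Indeed, the linearization $(u,c)\mapsto Lu-c$ maps $\{u\in C^{2,\alpha}\mid\int_Mu=0\}\times\R$ to $C^{0,\alpha}$ and has index zero. If $Lu=c$, then $c=0$, as we see at the extrema of $u$. The strong maximum principle then gives $u=0$. So the implicit function theorem applies, and the resulting solutions are smooth by Schauder theory.

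This set is also closed. At a maximum point of $\phi_t$ we have $A\leq\chi$, and at a minimum point $A\geq\chi$. Hence $|c_t|\leq\|H-F(\chi)\|_{C^0}$, and the right-hand sides $H_t+c_t$ are bounded in every $C^k$-norm. By \eqref{unbounded} and compactness, \eqref{sub} holds for all of them with the same $\delta$ and $R$. Theorem \ref{teor_main} gives a uniform $C^{2,\alpha}$-bound for $\phi_t-\sup_M\phi_t$, and $A$ stays in a compact subset of $\Gamma$. Schauder estimates bound all higher derivatives, so we can pass to the limit. Therefore $(*_1)$ is solvable.

Finally let $(\phi,c)$ and $(\phi',c')$ be two solutions, with tensors $A$ and $A'$. The function $u=\phi'-\phi$ satisfies
\[
\tr\big(\bar\Phi(\nabla^2u+W(du))\big)=c'-c\,,\qquad\bar\Phi:=\int_0^1F'(A+t(A'-A))\,dt>0\,.
\]
As above, $c'=c$ and $u$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{teor_Lag}$]
Let $\G$ be the family of Lagrangian planes. We recall from \cite{HLlag} why $\mathsf M$ is a hyperbolic polynomial with cone $\Gamma_\G$. The product defining $\mathsf M$ is a polynomial in $\tr A$ and in the symmetric functions of $\mu_1^2,\dots,\mu_n^2$. Hence it is a homogeneous $\mathrm U(n)$-invariant polynomial in $A$. The identity
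\[
\mathsf M(A+tI)=\prod_\epsilon(\Lambda_\epsilon(A)+nt)
\]
shows that it is hyperbolic with respect to $I$. For $P\in\G$ we have $JPJ=-P^\perp$, and so
\[
\tr(PA)=\frac12\tr A+\tr\Big(P\,\frac{A+JAJ}2\Big)\geq\frac12\tr A-\sum_j\mu_j\,.
\]
Equality holds on a Lagrangian plane spanned by eigenvectors for $-\mu_1,\dots,-\mu_n$. Thus the G\aa rding cone of $\mathsf M$ is $\Gamma_\G$.

Up to a positive factor, $\mathsf M_k$ is the derivative of $\mathsf M$ of order $2^n-k$ in the direction $I$. We use the following facts from G\aa rding's theory \cite{Garding,HLgar}.
\begin{itemize}
\item The polynomial $\mathsf M_k$ is hyperbolic. Its G\aa rding cone is the open convex cone $\Gamma=\{\mathsf M_1,\dots,\mathsf M_k>0\}$, which contains $\Gamma_\G$.
\item The function $\mathsf M_k^{1/k}$ is concave on $\Gamma$ and vanishes on $\partial\Gamma$.
\item The numbers $\Lambda_\epsilon(A)$, arranged in increasing order, do not decrease when an element of $\overline{\Gamma_\G}$ is added to $A$.
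\end{itemize}
Set $F=\log\mathsf M_k$ on $\Gamma$. Only the second limit in \eqref{unbounded} remains to be checked. Along $B+t\,e\otimes e$ none of the ordered numbers $\Lambda_\epsilon$ decreases, and the largest one, being at least $\frac12(\tr B+t)$, tends to infinity. On its positivity cone the $k$-th elementary symmetric function is increasing and affine in each variable, with positive slope. Hence $\mathsf M_k(B+t\,e\otimes e)\to\infty$. The theorem now follows from Lemma \ref{lem_examples} and Proposition \ref{prop_exist}, with $W=0$ and $b=\mathrm e^c$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{teor_cal}$]
Take $\Gamma=\Gamma_\G$ and $F=\log\mathsf D_p$. This function is smooth and $G$-invariant. It is concave by H\"older's inequality, because each function $B\mapsto\tr(PB)^{-p}$ is logarithmically convex.

Let $B_0\in\partial\Gamma$. The function $P\mapsto\tr(PB_0)$ is smooth and non-negative on the compact manifold $\G$, and it vanishes at some $P_0$. So it is at most $C|P-P_0|^2$. Since $2p\geq\dim\G$, the integral of $\tr(PB_0)^{-p}$ diverges. By Fatou's lemma $F(B)\to-\infty$ as $B\to B_0$.

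The first limit in \eqref{unbounded} holds because $F(tB)=F(B)+p\log t$. For the second, note that $P\mapsto|Pe|^2$ is real analytic on the connected manifold $\G$ and is not identically zero. It is therefore positive almost everywhere. By dominated convergence,
\[
\int_\G\big(\tr(PB)+t|Pe|^2\big)^{-p}dP\to0\qquad\text{as }t\to\infty\,.
\]
We conclude again by Lemma \ref{lem_examples} and Proposition \ref{prop_exist}.
\end{proof}

\end{document}
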